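\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\K}{\mathbf K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\ii}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}

\title[Separation of masses under strong mixing]{Separation of masses and
Ornstein--Zernike asymptotics for strongly mixing lattice systems and fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Ornstein--Zernike structure of correlations follows from
mixing alone. For finite range Gibbs fields which satisfy the strong mixing
condition, the Fourier--Laplace transforms of all truncated pair correlations
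of local observables obey a matrix renewal equation, and they continue
meromorphically to twice their common domain of convergence. The factor two is
optimal. The proof uses no small parameter, correlation inequality, graphical
representation or reflection positivity, and it applies to continuum fluids
such as hard spheres. We derive sharp, possibly oscillating, asymptotics for
lattice systems and for isotropic fluids, and the classical Ornstein--Zernike
formula in all directions for strongly mixing ferromagnets with an arbitrary
finitely supported single-spin law. For symmetric transfer matrices, the
spectrum below twice the mass gap consists of one-particle states.
\end{abstract}

\maketitle

\section{Introduction}
Ornstein and Zernike~\cite{OZ} based their theory of correlations in fluids on
a postulate now called separation of masses: the pair correlation is
generated, through a renewal equation, by a direct correlation function of
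strictly shorter range. In Fourier space this says that the leading
singularities of the structure factor are poles, which is still the working
hypothesis of liquid state theory~\cite{FW}.

Proofs are available in two kinds of situations. The first requires a small
parameter \cite{AK,PL,BF,MZ}; for the renewal equation in a dilute continuum gas
see~\cite{KT}. The second is the non-perturbative theory of Campanino, Ioffe and
Velenik \cite{CIV03,CIV04}, which grew out of \cite{CCC,CI} and has been
extended to Potts models~\cite{CIV08}, to the Ising model in a field~\cite{Ott}
and, recently, to supercritical percolation \cite{AoKh,FH}; see also the
survey~\cite{OV}. It starts from a representation of the correlation function
as a sum of positive weights of connected objects. No such representation can
exist when correlations change sign, as they may for frustrated spins or hard
spheres. It was suggested in~\cite{CIV04} that the BK-type inequality for the
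weights could be replaced by a mixing assumption. We prove that mixing can
replace the representation altogether.

Throughout, $d\geq2$. The spins $\sigma_x$, $x\in\Z^d$, take values in a
standard Borel space $S$ with an a priori probability measure $\lambda_0$ and a
marked point $o$. The interaction $(\Phi_A)$ is translation invariant, includes
the temperature, and vanishes when $\operatorname{diam}A>r$. We treat three
classes of models.

\medskip
\noindent\textbf{Lattice spin systems.} $S$ is a compact metric space, the
$\Phi_A$ are real and continuous, and $o$ is arbitrary.

\medskip
\noindent\textbf{Hard-core lattice gases.} $S$ is finite and $\lambda_0(o)>0$.
The $\Phi_A$ take values in $(-\infty,\infty]$ and vanish whenever one of their
arguments is $o$.

\medskip
\noindent\textbf{Simple fluids.} Particles in $\R^d$ at activity $\mathsf z$
interact through a radial pair potential $U$ which is measurable, bounded below,
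of finite range, and equal to $+\infty$ near the origin. The spin $\sigma_x$ is
the configuration in the cell $x+[0,1)^d$. Thus $S$ is the set of hard-core
configurations in a unit cell, $\lambda_0$ is the Poisson law conditioned on
$S$, and $o$ is the empty configuration.

\medskip
A \emph{local function} is a bounded measurable function of finitely many spins.
Let $\gamma_\Lambda f(\eta)$ be the Gibbs expectation of $f$ in $\Lambda$ with
boundary condition $\eta$. Given $L\in\mathbb N$, call a set \emph{regular} if
it is a union of blocks $y+\{0,\dots,L-1\}^d$, $y\in L\Z^d$. Our standing
assumption is \emph{strong mixing} \cite{DS,MO}: there exist $L$, $C$ and $c_0>0$
such that
\begin{equation}\label{SM}
|\gamma_\Lambda f(\eta)-\gamma_\Lambda f(\eta')|\leq
C\,|X|\,e^{-c_0\operatorname{dist}(i,X)}\,\|f\|_\infty
\end{equation}
whenever $\Lambda$ is finite and regular, $f$ is supported in $X\subset\Lambda$,
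and $\eta,\eta'\in S^{\Z^d}$ differ only at $i\notin\Lambda$. This condition is
not perturbative. For finite-spin systems on $\Z^2$ it follows from weak mixing,
that is, from exponential decay of the influence of the whole
boundary~\cite{MOS}. It holds for the nearest-neighbour Ising model in every
dimension and every field when $\beta<\beta_{\mathrm c}$~\cite{DSS}. It holds
for repulsive fluids when $\mathsf z\int(1-e^{-U})<e$~\cite{MP}, which goes
beyond the radius of convergence of the Mayer series.

Under~\eqref{SM} there is a unique Gibbs state $\mu$. Write $\mu(f;g)$ for the
covariance and $\tau_xg$ for the translate of $g$ by $x$, and set
\[
G_{f,g}(x)=\mu(f;\tau_xg),\qquad
\G_{f,g}(z)=\sum_{x\in\Z^d}e^{(z,x)}G_{f,g}(x),\quad z\in\mathbb C^d .
\]
Let $\K$ be the interior of the set of $t\in\R^d$ at which these series converge
absolutely for all local $f,g$. It is convex and contains the origin. It plays
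the role of the Wulff shape of~\cite{CIV04}, and
$\xi(x)=\sup_{t\in\K}(t,x)$ that of the inverse correlation length. Our main
result is the following.

\begin{thm}\label{thm_main}
Assume~\eqref{SM}. For all local $f,g$, the function $\G_{f,g}$ extends
meromorphically to $2\K+\ii\R^d$. Every point of $2\K$ has a neighbourhood $Z$
such that, on $Z+\ii\R^d$,
\begin{equation}\label{OZeq}
\G_{f,g}=\W^{f,g}+\W_R^{g}\,(1-\W_0)^{-1}\,\W_L^{f}.
\end{equation}
Here all four $\W$'s are holomorphic, $\W_0$ is a finite square matrix which
does not depend on $f,g$, and $\Delta=\det(1-\W_0)\not\equiv0$. For $f,g$
supported in a given ball, the scalar $\W^{f,g}$, the row $\W_R^g$ and the column
$\W_L^f$ depend linearly on the functions indicated, and they are locally bounded
uniformly in $\|f\|_\infty,\|g\|_\infty\leq1$.

The union $V$ of the polar sets of all the $\G_{f,g}$ is an analytic
hypersurface, and it meets $t+\ii\R^d$ for every $t\in\partial\K$.
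\end{thm}

\begin{rem}\upshape
Formula~\eqref{OZeq} is a matrix version of the renewal equation
in~\cite[Section~5]{CIV04}, which is obtained there in a small neighbourhood of
$\partial\K$. The factor $2$ cannot be increased. Take two independent planar
Ising models $\sigma,\sigma'$ at $\beta<\beta_{\mathrm c}$. By the FKG
inequality, $\K$ is the interior of the Ising Wulff shape. For
$f=\sigma_0\sigma'_0$ and $m=\xi(e_1)$, the asymptotics of~\cite{CIV03} give
$\G_{f,f}(se_1)\asymp(2m-s)^{-1/2}$ as $s\uparrow2m$, which is not a pole.
\end{rem}

The poles determine the asymptotics. We write $n_x=x/|x|$.

\begin{thm}\label{thm_gen}
Assume~\eqref{SM}. Then $\partial\K$ is real analytic outside a closed set of
dimension at most $d-2$. Let $\mathcal U$ be the part of the analytic locus where
the Gaussian curvature is not zero. For every $t$ in an open subset of
$\mathcal U$ of full measure, there exist a neighbourhood
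$\mathcal N\subset\mathbb S^{d-1}$ of the outer normal at $t$, an integer
$\kappa\geq0$ and finitely many analytic maps $p_j:\mathcal N\to\R^d$, distinct
modulo $2\pi\Z^d$, such that
\begin{equation}\label{OZgen}
G_{f,g}(x)=\frac{|x|^{\kappa}\,e^{-\xi(x)}}{|x|^{(d-1)/2}}
\Bigl(\sum_j\Psi_j^{f,g}(n_x)\,e^{-\ii(p_j(n_x),x)}+O(|x|^{-1})\Bigr)
\end{equation}
for all local $f,g$, uniformly in $n_x\in\mathcal N$. The amplitudes
$\Psi_j^{f,g}$ are analytic, and for some $f,g$ they do not all vanish
identically.
\end{thm}

For a fluid, $G_{f,g}(x)$ makes sense for all $x\in\R^d$, and isotropy removes the
restrictions on the direction. Let $\rho_1,\rho_2$ be the one- and two-particle
densities.

\begin{thm}\label{thm_fluid}
Consider a simple fluid which satisfies~\eqref{SM}. Then $\K$ is a ball of
radius $m\in(0,\infty]$, and the Fourier--Laplace transform of
$\rho_2(0,x)-\rho_1^2$ extends meromorphically to $\{|\re z|<2m\}$. If $m<\infty$,
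there exist an integer $\kappa\geq0$ and finitely many distinct $q_j\in\R$ such
that, for all local $f,g$, uniformly as $|x|\to\infty$ in $\R^d$,
\begin{equation}\label{OZfluid}
G_{f,g}(x)=\frac{|x|^{\kappa}\,e^{-m|x|}}{|x|^{(d-1)/2}}
\Bigl(\sum_j\Psi_j^{f,g}(n_x)\,e^{\ii q_j|x|}+O(|x|^{-1})\Bigr).
\end{equation}
For some $f,g$ the amplitudes do not all vanish.
\end{thm}

By a \emph{ferromagnet} we mean a model in which $S\subset\R$ is finite,
$|S|\geq2$, $\lambda_0$ is any law with full support, and
$\Phi_{\{x,y\}}=-J_{x-y}\sigma_x\sigma_y$, where $J\geq0$ has finite range and is
positive between nearest neighbours.

\begin{thm}\label{thm_ferro}
Consider a ferromagnet which satisfies~\eqref{SM}. Then $\K$ is bounded, and
$\partial\K$ is analytic with everywhere positive Gaussian curvature. For all
local $f,g$, uniformly as $|x|\to\infty$,
\[
G_{f,g}(x)=\frac{e^{-\xi(x)}}{|x|^{(d-1)/2}}
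\bigl(\Psi^{f,g}(n_x)+O(|x|^{-1})\bigr).
\]
The function $\Psi^{f,g}$ is analytic. It is strictly positive if $f$ and $g$ are
increasing and not constant.
\end{thm}

\begin{rem}\upshape
The weaker form of Theorem~\ref{thm_gen} reflects real phenomena. Correlations
of antiferromagnets oscillate, and uncoupled chains have a flat $\partial\K$.
Multiple poles occur as well. Generate two $\pm1$ fields $\sigma,\sigma'$ layer
by layer, the spins of a layer being conditionally independent with means
$(a*\sigma)_{x-e_1}$ and $(a*\sigma')_{x-e_1}+\epsilon\sigma_{x-e_1}$, where $a$ is
a finitely supported kernel within the layer. For small nonzero $a$ and
$\epsilon$ this is a weakly interacting Gibbs field, and
$\G_{\sigma_0,\sigma'_0}$ has a double pole on $\{e^{z_1}\hat a=1\}$.

For fluids we do not prove that $m<\infty$ or that $\kappa=0$, nor that the
leading amplitude of a prescribed observable is nonzero. Nothing is claimed at
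phase coexistence, where~\eqref{SM} fails, or for infinite range interactions,
where Ornstein--Zernike decay can fail at high temperature~\cite{AIOV}.
\end{rem}

The idea of the proof is to count particles by counting discrete derivatives.
If one boundary spin has influence $e^{-an}$ at distance $n$, then the mixed
second derivative with respect to two distant boundary spins is of order
$e^{-2an}$. A function whose distant mixed derivatives vanish is a sum of terms of
bounded diameter, and modulo translations these form an essentially finite
dimensional space. This gives~\eqref{OZeq} up to the rate $2a$.
Formula~\eqref{OZeq} in turn improves $a$, until $a$ reaches the true mass.

Several ingredients are borrowed. That the essential spectrum comes from distant
clusters is the principle of the Hunziker--van Winter--Zhislin theorem.
Oscillation seminorms go back to Dobrushin, and second order estimates in his
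uniqueness regime to Gross~\cite{Gr}. Splitting a transfer operator into a small
part and a finite rank part is the Doeblin--Fortet method. Its combination with
the Fourier transform appears, at weak coupling, in \cite{MZ,BR}. The passage
from poles to asymptotics follows the method described in~\cite{PW}.

\subsection*{Road-map to the paper}
Section~\ref{sec_resp} bounds the first and second order response to the
boundary condition. Theorem~\ref{thm_main} is proved in Section~\ref{sec_sep},
Theorems~\ref{thm_gen} and~\ref{thm_fluid} in Section~\ref{sec_asym}, and
Theorem~\ref{thm_ferro} in Section~\ref{sec_ferro}. Section~\ref{sec_QFT} gives
the consequence for the particle spectrum of lattice field theories.

\section{Response to the boundary condition}\label{sec_resp}
We enlarge $r$ so that $r\geq L\sqrt d$. Let $B_a(i)$ be the union of the blocks
which meet the Euclidean ball of radius $a$ around $i$. A function is
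\emph{quasilocal} if it is a uniform limit of local functions. If $\Lambda$ is
infinite and regular, then $\gamma_{\Lambda\cap B_a(0)}f$ converges uniformly for
local $f$, by~\eqref{SM}. The limit is a probability kernel $\gamma_\Lambda$ which
preserves quasilocality. We have $\gamma_\Lambda\gamma_{\Lambda'}=\gamma_\Lambda$
for $\Lambda'\subset\Lambda$, and $\gamma_{\Z^d}f=\mu(f)$.

Let $O_X$ be the operator which sets the spins in $X$ equal to $o$, and let
$\nabla_X=1-O_X$. These are commuting projections. Put
\[
\delta_i(f)=\|\nabla_if\|_\infty,\qquad
\delta_{ij}(f)=\|\nabla_i\nabla_jf\|_\infty ,
\]
so that $\delta_{ii}=\delta_i$ and $\delta_{ij}\leq2\delta_i$. For quasilocal $f$,
telescoping gives
\begin{equation}\label{tele}
\|\nabla_Xf\|_\infty\leq\sum_{k\in X}\delta_k(f),\qquad
\|\nabla_X\nabla_Yf\|_\infty\leq\sum_{k\in X,\,l\in Y}\delta_{kl}(f).
\end{equation}

Let $\Lambda$ be regular, let $i\notin\Lambda$, and let $\nu$ be the law of the
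spins in $\Lambda$ under a boundary condition with $\eta_i=o$. Besides
\eqref{SM} and the finite range, we use two properties of our models. Both hold
uniformly in $\Lambda$, $i$ and $\eta$.
\begin{itemize}
\item \textbf{Bounded densities.} Giving $\eta_i$ the value $s$ multiplies $\nu$
by a density $\rho_i=\rho_i^s\leq C$ which depends only on spins within distance
$r$ of $i$. If also $j\notin\Lambda$, $\eta_j=o$ and $|i-j|>r$, then changing both
spins multiplies $\nu$ by $\rho_i\rho_j/\nu(\rho_i\rho_j)$, and
$\nu(\rho_i\rho_j)\geq1/C$.
\item \textbf{Total boundedness.} For every $\epsilon>0$ there is a measurable map
$\pi:S\to S$ with finite image such that $\pi(o)=o$ and
$\nu(|\rho_i^s-\rho_i^{\pi(s)}|)\leq\epsilon$ for all $s$.
\end{itemize}
Indeed, $\rho_i$ is a normalized Boltzmann factor. This factor is bounded above,
in the case of fluids because a cell holds boundedly many particles. For spin
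systems it is also bounded below. In the other two cases it equals $1$ when the
nearby spins of $\Lambda$ are all $o$, an event of probability at least $1/C$.
Total boundedness is trivial for finite $S$, and follows from uniform continuity
for compact $S$. For fluids, the one-particle density under $\nu$ is bounded.
Moving a particle of $s$ by $y$ therefore changes $\rho_i^s$ in $L^1(\nu)$ by at
most $C\|e^{-U(\cdot+y)}-e^{-U}\|_{L^1(\R^d)}$, which tends to zero with $y$.

\begin{lem}\label{lem_cov}
There exist $C,c_1>0$ with the following property. Let $\nu$ be the Gibbs law in a
regular set $\Lambda$, with any boundary condition. Let $f$ be quasilocal, and let
$\chi$ be supported within distance $\varrho\geq r$ of a site $i$. Then, for
$0<\theta\leq c_1$,
\begin{equation}\label{cov}
|\nu(f;\chi)|\leq C\|\chi\|_\infty\,e^{2\theta\varrho}
\sum_{k\in\Lambda}e^{-\theta|k-i|}\delta_k(f).
\end{equation}
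If $\varrho=r$, then $\|\chi\|_\infty$ may be replaced by
$(\|\chi\|_\infty\,\nu(|\chi|))^{1/2}$.
\end{lem}

\begin{proof}
Freeze the spins outside $\Lambda$. Let $X_a=\Lambda\cap B_a(i)$ and
$a_0=\lceil2\varrho\rceil$, and write
\begin{equation}\label{mart}
\chi-\nu(\chi)=\sum_{a\geq a_0}\chi_a,\qquad
\chi_{a_0}=\chi-\gamma_{X_{a_0}}\chi,\qquad
\chi_a=\gamma_{X_{a-1}}\chi-\gamma_{X_a}\chi\quad(a>a_0).
\end{equation}
The function $\chi_a$ is supported within distance $a+2r$ of $i$, and
$\gamma_{X_a}\chi_a=0$. For $a>a_0$, the function $\gamma_{X_a}\chi$ is an average
of $\gamma_{X_{a-1}}\chi$ over spins at distance at least $(a-1)/2$ from the
support of $\chi$. So~\eqref{SM} gives
$\|\chi_a\|_\infty\leq C\|\chi\|_\infty e^{-2c_1a}$, with $c_1=c_0/8$. Since
$O_{X_a}f$ does not depend on the spins in $X_a$,
\[
|\nu(f\chi_a)|=|\nu(\chi_a\nabla_{X_a}f)|\leq\nu(|\chi_a|)\sum_{k\in X_a}\delta_k(f).
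\]
Sum over $a$. The coefficient of $\delta_k(f)$ is at most $C\|\chi\|_\infty$ if
$k\in X_{a_0}$, and at most $C\|\chi\|_\infty e^{-2c_1|k-i|}$ otherwise. This
proves~\eqref{cov}. For the last claim, take the geometric mean of the bound on
$\|\chi_a\|_\infty$ and the bound $\nu(|\chi_a|)\leq2\nu(|\chi|)$.
\end{proof}

In particular $|G_{f,g}(x)|\leq C_{f,g}\,e^{-c_1|x|}$.

\begin{lem}\label{lem_second}
Let $\Lambda$ be regular and $c_2=c_1/8$. Put
$a_{ik}=\mathbf 1_{\{k=i\}}+Ce^{-c_2|i-k|}\mathbf 1_{\{k\in\Lambda\}}$, where $C$
is a large constant independent of $\Lambda$. Then, for quasilocal $f$ and
$i,j\notin\Lambda$,
\[
\delta_i(\gamma_\Lambda f)\leq\sum_ka_{ik}\delta_k(f),\qquad
\delta_{ij}(\gamma_\Lambda f)\leq\sum_{k,l}a_{ik}a_{jl}\,\delta_{kl}(f).
\]
\end{lem}

\begin{proof}
Fix $\eta$, and regard all functions as functions of the spins in $\Lambda$, with
$\eta$ outside. If $\nu$ is the law in $\Lambda$ when $\eta_i$ is replaced by $o$,
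then
\[
\nabla_i\gamma_\Lambda f(\eta)=\nu(\rho_i\nabla_if)+\nu(O_if;\rho_i).
\]
Lemma~\ref{lem_cov} gives the first bound, even with $c_1$ in place of $c_2$. This
also gives the second bound for $i=j$.

Let $i\neq j$. Now let $\nu$ be the law when both $\eta_i$ and $\eta_j$ are
replaced by $o$, and let $\nu_i,\nu_j,\nu_{ij}$ be the laws when $\eta_i$, $\eta_j$
or both are restored. With $F=O_iO_jf$,
\begin{align*}
\nabla_i\nabla_j\gamma_\Lambda f(\eta)={}&\nu_{ij}(\nabla_i\nabla_jf)
+(\nu_{ij}-\nu_i)(\nabla_iO_jf)+(\nu_{ij}-\nu_j)(O_i\nabla_jf)\\
&+(\nu_{ij}-\nu_i-\nu_j+\nu)(F).
\end{align*}
The first term is at most $\delta_{ij}(f)$. By Lemma~\ref{lem_cov} the second is at
most $C\sum_{l\in\Lambda}e^{-c_1|j-l|}\delta_{il}(f)$, and the third is symmetric to
it. If $|i-j|\leq r$, the same lemma bounds the last term by
$C\sum_{k\in\Lambda}e^{-c_1|i-k|}\delta_k(f)$, which suffices.

If $|i-j|>r$, put $\varphi=\rho_i-1$ and $\psi=\rho_j-1$. The last term equals
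\[
\frac{\nu(F;\varphi\psi)-\nu(\varphi\psi)\,[\nu(F;\varphi)+\nu(F;\psi)]}
{\nu(\rho_i\rho_j)} .
\]
We have $|\nu(\varphi\psi)|\leq Ce^{-c_1|i-j|}$, and
\begin{equation}\label{tri}
|i-j|+|i-k|\geq\tfrac12(|i-k|+|j-k|).
\end{equation}
So Lemma~\ref{lem_cov} bounds the subtracted product as required. Expand
$\varphi$ around $i$ and $\psi$ around $j$ as in~\eqref{mart}. Then
$\nu(F;\varphi\psi)=\sum_{a,b}\nu(F;\varphi_a\psi_b)$, and
$\|\varphi_a\psi_b\|_\infty\leq Ce^{-2c_1(a+b)}$.

Suppose that $a+b+4r<|i-j|$, and put $X=\Lambda\cap B_a(i)$ and
$Y=\Lambda\cap B_b(j)$. Then
$\gamma_X(\varphi_a\psi_b)=\gamma_Y(\varphi_a\psi_b)=0$. Hence
\[
|\nu(F;\varphi_a\psi_b)|=|\nu(\varphi_a\psi_b\nabla_X\nabla_YF)|
\leq Ce^{-2c_1(a+b)}\sum_{k\in X,\,l\in Y}\delta_{kl}(f),
\]
and the sum over $a,b$ has the required form. For the remaining pairs $a,b$, the
product $\varphi_a\psi_b$ is supported within distance $2(a+b)+6r$ of $i$.
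Lemma~\ref{lem_cov} with $\theta=c_1/4$ gives
\[
|\nu(F;\varphi_a\psi_b)|\leq Ce^{-c_1(a+b)}\sum_{k\in\Lambda}e^{-c_1|k-i|/4}\delta_k(f).
\]
Sum over $a+b\geq|i-j|-4r$ and use~\eqref{tri}.
\end{proof}

\section{Separation of masses}\label{sec_sep}
Fix a \emph{rational direction} $u$, that is, a unit vector proportional to an
integer vector. Write $x^\perp$ for the component of $x$ orthogonal to $u$. Let
$H$ be the union of the blocks $y+\{0,\dots,L-1\}^d$ with $(u,y)<0$, so that
\[
\{(u,x)<-r\}\subset H\subset\{(u,x)<r\}.
\]
Let $\partial H$ be the set of sites outside $H$ which interact with $H$. The group
$\Gamma=L\Z^d\cap u^\perp$ has rank $d-1$ and acts on $\partial H$ with finitely many
orbits. We fix a set $\partial_0$ of representatives.

For $0<\alpha\leq c_2/4$ define
\[
\|f\|=\sum_{i,j}w_{ij}\,\delta_{ij}(f),\qquad
w_{ij}=e^{\alpha\max(|i^\perp|,|j^\perp|)} .
\]
Note that $w_{ii}\leq w_{ij}\leq w_{kl}\,e^{\alpha(|i-k|+|j-l|)}$. Let $\cB$ be the
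Banach space of quasilocal functions of the spins in $\partial H$ with
$\|f\|<\infty$, modulo constants. For $v=nu\in L\Z^d$ with $n\geq10r$, the
transfer operator
\[
Tf=\gamma_H\,\tau_{-v}f
\]
is bounded on $\cB$, by Lemma~\ref{lem_second}. It commutes with the translations
in $\Gamma$.

Let $D_n$ be the union of the blocks which meet $\{(u,x)\leq-n+2r\}$. If
$f\in\cB$, then $\tau_{-v}f$ is supported in $D_n$. For $\ell\geq n$ put
$Q_i=H\cap B_\ell(i)$, and define the influence of one boundary spin at depth $n$:
\[
\cI(n,\ell)=\sup\bigl\{\delta_i(\gamma_{Q_i}f)\,:\,i\in\partial H,\
f\text{ supported in }D_n,\ \|f\|_\infty\leq1\bigr\}.
\]
Put $c_3=c_2/2$. In the next two lemmas, $C$ does not depend on $u$, $n$, $\ell$ or
$\alpha$.

\begin{lem}\label{lem_far}
For $f\in\cB$,
\[
N(Tf):=\sum_{|i-j|>3\ell}w_{ij}\,\delta_{ij}(Tf)\leq
C\ell^{2d}e^{3\alpha\ell}\bigl(\cI(n,\ell)^2+e^{-c_3\ell}\bigr)\|f\| .
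\]
\end{lem}

\begin{proof}
Let $F=\tau_{-v}f$, so that $\|F\|=\|f\|$. Fix $i,j\in\partial H$ with
$|i-j|>3\ell$. The sets $Q_i\cup\{i\}$ and $Q_j\cup\{j\}$ do not interact. Put
$g=\gamma_{Q_i\cup Q_j}F$. Then $Tf=\gamma_Hg$, and
\[
\nabla_i\nabla_jg=(\nabla_i\gamma_{Q_i})(\nabla_j\gamma_{Q_j})F .
\]
Fix the spins outside $Q_i\cup Q_j$. The right-hand side is the integral of $F$
against a product of two signed measures, one on the spins in $Q_i\cap D_n$ and one
on those in $Q_j\cap D_n$. Each has total mass zero and total variation at most
$\cI=\cI(n,\ell)$. We may therefore replace $F$ by $\nabla_{Q_i}\nabla_{Q_j}F$, and
\eqref{tele} gives
\[
\delta_{ij}(g)\leq\cI^2\sum_{k\in Q_i,\,l\in Q_j}\delta_{kl}(F).
\]
Apply Lemma~\ref{lem_second} to $\gamma_Hg$. Since $g$ does not depend on the spins
in $Q_i\cup Q_j$, every nonzero term with $(k,l)\neq(i,j)$ has $|k-i|>\ell$ or
$|l-j|>\ell$. In these terms, bound $\delta_{kl}(g)$ by Lemma~\ref{lem_second} with
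$\Lambda=Q_i\cup Q_j$. We obtain
\[
\delta_{ij}(Tf)\leq\delta_{ij}(g)
+Ce^{-c_2\ell/2}\sum_{k,l}e^{-c_2(|i-k|+|j-l|)/2}\delta_{kl}(F).
\]
Multiply by $w_{ij}$ and sum over $i,j$.
\end{proof}

For a finite dimensional space $\mathcal X$, let $\ell^1_\alpha(\mathcal X)$ be the
space of maps $c:\Gamma\to\mathcal X$ with $\sum_ye^{\alpha|y|}|c(y)|<\infty$.

\begin{lem}\label{lem_split}
There exist a finite dimensional space $\mathcal X$ and bounded operators
$\mathsf A:\cB\to\ell^1_\alpha(\mathcal X)$ and
$\mathsf J:\ell^1_\alpha(\mathcal X)\to\cB$, commuting with $\Gamma$, such that
\[
T=R+\mathsf J\mathsf A,\qquad
\|R\|\leq C\ell^{4d}e^{12\alpha\ell}\bigl(\cI(n,\ell)^2+e^{-c_3\ell}\bigr).
\]
\end{lem}

\begin{proof}
Let $F=Tf$. Order $\partial H$ lexicographically and put
$F_k=O_{\{j<k\}}\nabla_kF$. Then $\|F_k\|_\infty\leq\delta_k(F)$, and
$F=\sum_kF_k$ modulo constants. (This is telescoping for local $F$, and follows in
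general by dominated convergence.) Let $\pi$ be the map given by total boundedness,
for an $\epsilon$ to be chosen. Obtain $F_k^\circ$ from $F_k$ by replacing
$\sigma_j$ with $o$ when $|j-k|>3\ell$, and with $\pi(\sigma_j)$ when
$|j-k|\leq3\ell$.

Let $\mathcal X_k$ be the finite dimensional space of functions of the variables
$\pi(\sigma_j)$, $j\in\partial H$, $|j-k|\leq3\ell$. Define
\[
\mathcal X=\bigoplus_{k\in\partial_0}\mathcal X_k,\qquad
(\mathsf Af)(y)=(\tau_{-y}F^\circ_{k+y})_{k\in\partial_0},\qquad
\mathsf Jc=\sum_{y\in\Gamma}\sum_{k\in\partial_0}\tau_yc_k(y).
\]
These operators are bounded and commute with $\Gamma$, and
$Rf=\sum_k(F_k-F_k^\circ)$.

Put $e_k=\|F_k-F_k^\circ\|_\infty$. The first replacement changes $F_k$ by at most
$\sum_{|j-k|>3\ell}\delta_{kj}(F)$. Replacing one spin $\sigma_j=s$ by $\pi(s)$
changes $F$ by a covariance $\nu(\tau_{-v}f;\rho_j^s-\rho_j^{\pi(s)})$, to which the
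last claim of Lemma~\ref{lem_cov} applies. Hence
\[
\sum_kw_{kk}\,e_k\leq N(F)+C_\ell\sqrt\epsilon\,\|f\| .
\]
Since $F_k^\circ$ is supported within distance $3\ell$ of $k$,
\[
\delta_i(Rf)\leq2\sum_{|k-i|\leq3\ell}e_k+\sum_{|k-i|>3\ell}\delta_{ik}(F).
\]
For $|i-j|\leq6\ell$ use $\delta_{ij}(Rf)\leq2\delta_i(Rf)$. For $|i-j|>6\ell$ we
have $\delta_{ij}(Rf)=\delta_{ij}(F)$. Altogether
\[
\|Rf\|\leq C\ell^{2d}e^{9\alpha\ell}\bigl(N(F)+C_\ell\sqrt\epsilon\,\|f\|\bigr).
\]
Choose $\epsilon$ small and apply Lemma~\ref{lem_far}.
\end{proof}

Let us call a rate $a>0$ \emph{admissible} for $u$ if
\[
\limsup_{n\to\infty}\frac1n\log\cI(n,Mn)\leq-\min(a,c_3M)
\qquad\text{for every }M\geq1 .
\]
By~\eqref{SM}, the rate $c_0$ is admissible. For $f$ supported in $H$ and $g$
supported in $H^c$, consider the forward sum
\[
\G^+_{f,g}(z)=\sum_{N\geq0}\sum_{y\in\Gamma}e^{(z,Nv+y)}\,G_{f,g}(Nv+y).
\]

\begin{lem}\label{lem_renewal}
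For $0<b<2a$ there exists $\alpha_0=\alpha_0(a,b)>0$, independent of $u$, with the
following property. If $a$ is admissible for $u$ and $\alpha\leq\alpha_0$, then the
representation~\eqref{OZeq}, with the properties listed in
Theorem~\ref{thm_main}, holds for
\[
Z=\{t\in\R^d\,:\,-\alpha<(t,u)<b,\ |t^\perp|<\alpha\}.
\]
Moreover, for a suitable $v=nu$, locally uniformly on $Z+\ii\R^d$,
\begin{equation}\label{unif}
|\Delta\,\G^+_{f,g}|\leq C'e^{6\alpha\varrho}\,\|f\|_\infty\|g\|_\infty
\end{equation}
when $f$ and $g$ are supported within distance $\varrho\geq r$ of the origin. The
constant $C'$ does not depend on $\varrho$.
\end{lem}

\begin{proof}
Take $M=\max(1,2a/c_3)$, $\alpha_0=\min(c_2/4,(2a-b)/(13M))$ and $\ell=Mn$. By
Lemma~\ref{lem_split} we can fix $n$ so large that $\|R\|\leq e^{-bn}$. Put
$\lambda=e^{(z,v)}$. Then $P=(1-\lambda R)^{-1}$ is holomorphic for
$\re(z,u)<b$.

Define $\mathsf C_gF=(\mu(F;\tau_yg))_{y\in\Gamma}$. By Lemma~\ref{lem_cov} with
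$\theta=2\alpha$, this is an operator $\cB\to\ell^1_\alpha(\mathbb C)$ of norm at
most $C_\alpha e^{4\alpha\varrho}\|g\|_\infty$. Also
$\|\gamma_Hf\|\leq C\varrho^{2d}e^{\alpha\varrho}\|f\|_\infty$. Since $g$ and its
forward translates are supported in $H^c$, the DLR equations give
\begin{equation}\label{transfer}
G_{f,g}(Nv+y)=(\mathsf C_gT^N\gamma_Hf)(y).
\end{equation}
For small $|\lambda|$,
\[
\sum_{N\geq0}\lambda^NT^N=P+P\mathsf J\,(1-\lambda\mathsf AP\mathsf J)^{-1}\,\lambda\mathsf AP .
\]
Now apply the transform $c\mapsto\sum_ye^{(z,y)}c(y)$, which is bounded on
$\ell^1_\alpha$ and holomorphic for $|\re z^\perp|<\alpha$. A bounded operator
between $\ell^1_\alpha$ spaces which commutes with $\Gamma$ is a convolution, and
it becomes multiplication by a matrix. We find that $\G^+_{f,g}$ has the
form~\eqref{OZeq}, where $\W^{f,g}$, $\W_R^g$, $\W_0$ and $\W_L^f$ are the
transforms of
\[
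\mathsf C_gP\gamma_Hf,\qquad\mathsf C_gP\mathsf J,\qquad
\lambda\mathsf AP\mathsf J,\qquad\lambda\mathsf AP\gamma_Hf .
\]
As $\lambda\to0$ we have $\Delta\to1$. So $\Delta$ does not vanish identically on
any complex line parallel to $u$. The norm bounds above give~\eqref{unif}.

The corresponding sum over $N<0$ converges on $Z+\ii\R^d$, because
$|G_{f,g}(x)|\leq C_{f,g}e^{-c_1|x|}$. We add it to $\W^{f,g}$. This
gives~\eqref{OZeq} for the sum $\G'_{f,g}$ over the sublattice
$\Gamma'=\Z v\oplus\Gamma$. Finally, let $f,g$ be arbitrary functions supported in a
given ball. Choose $x_0$ so that the ball translated by $-x_0$ lies in $H$. Choose
representatives $x_1,\dots,x_I$ of $\Z^d/\Gamma'$ which translate the ball into
$H^c$. Then
\[
\G_{f,g}(z)=\sum_{k=1}^Ie^{(z,x_0+x_k)}\,\G'_{\tau_{-x_0}f,\,\tau_{x_k}g}(z),
\]
which again has the form~\eqref{OZeq}, with the same $\W_0$.
\end{proof}

It remains to raise $a$ to the true mass. For this we bound the influence of a
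boundary spin by covariances in the bulk.

\begin{lem}\label{lem_bulk}
Fix $M\geq1$ and let $\ell=Mn$. For large $n$,
\[
\cI(n,\ell)\leq4\sup|\mu(f;g)|+e^{-c_3\ell}.
\]
The supremum is over $f,g$ bounded by $1$ and supported within distance $2\ell$ of
the origin, with $f$ supported in $D_n$ and $g$ in $\{(u,x)\geq-2\sqrt n\}$.
\end{lem}

\begin{proof}
By translation we may take $i\in\partial_0$. Write $Q=Q_i$ and $D=Q\cap D_n$. The
sign $\approx$ denotes equality up to $O(e^{-c_0\ell/5})$; note that $c_3<c_0/5$.
Let $f$ be as in the definition of $\cI$. Freezing the spins outside $Q$, we may
assume that it is supported in $D$.

We first shrink its support. With $\nu$ and $\rho_i$ as in Section~\ref{sec_resp},
\[
\nabla_i\gamma_Qf(\eta)=\nu\bigl(f(\rho_i-1)\bigr)
=\nu\bigl(f(\gamma_{Q\setminus D}\rho_i-1)\bigr).
\]
By~\eqref{SM}, $\gamma_{Q\setminus D}\rho_i$ is $\approx$ a function of the spins in
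$D'=D\cap B_{\ell/3}(i)$. So we may replace $f$ by its $\nu$-conditional
expectation given these spins. From now on $f$ is supported in $D'$.

Let $Y$ be the union of the blocks of $B_{2\ell/3}(i)$ contained in
$\{(u,x)\leq-\sqrt n\}$. It lies at distance at least $\sqrt n/2$ from $Q^c$.
Changing one boundary spin $\eta_k$ from $o$ to another value multiplies the
marginal of $\gamma_Q$ on $Y$ by $\gamma_{Q\setminus Y}\rho_k$. This factor has mean
$1$, and by~\eqref{SM} its oscillation is at most $C\ell^de^{-c_0\sqrt n/2}$. Only
$O(\ell^d)$ boundary spins matter. Hence, for large $n$, the marginals for any two
boundary conditions have relative density at most $2$. The marginal of $\mu$ is a
mixture of them, so each has density at most $2$ with respect to it.

Let $Q'$ be the union of the blocks of $Y$ at distance more than $r$ from $Y^c$. It
contains $D'$, and $\gamma_{Q'}f$ is supported in $Y\setminus Q'$. A site of
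$Y\setminus Q'$ either belongs to $Y'=(Y\setminus Q')\cap\{(u,x)\geq-2\sqrt n\}$, or
is at distance at least $\ell/4$ from $D'$. By~\eqref{SM},
$\gamma_{Q'}f\approx\tilde f$ for some $\tilde f$ supported in $Y'$. Let
$g_\eta\leq2$ be the density, with respect to $\mu$, of the marginal on $Y'$ of
$\gamma_Q$ with boundary condition $\eta$. Then
\[
\gamma_Qf(\eta)\approx\gamma_Q\tilde f(\eta)=\mu(\tilde fg_\eta)
\approx\mu(fg_\eta)=\mu(f)+\mu(f;g_\eta).
\]
Subtract the same relation for the second boundary condition.
\end{proof}

We shall use the following \emph{division principle}. Let $\Delta$ be holomorphic
and nowhere locally zero, and let $(F_\beta)$ be a family of holomorphic functions.
If $(\Delta F_\beta)$ is locally uniformly bounded, then so is $(F_\beta)$. Indeed,
each point is the centre of a small complex disc on whose boundary circle
$\Delta\neq0$. The same is true of nearby translates of this disc, and the maximum
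principle applies.

\begin{lem}\label{lem_boot}
Every $a>0$ with $au\in\K$ is admissible for $u$.
\end{lem}

\begin{proof}
Since $c_0$ is admissible, it suffices to prove the following: if $a$ is
admissible, $0<a'<2a$ and $a'u\in\K$, then $a'$ is admissible.

Apply Lemma~\ref{lem_renewal} with $b\in(a',2a)$ and any $\alpha\leq\alpha_0$, and
keep the resulting vector $v$ fixed. Because $a'u\in\K$, every $\G^+_{f,g}$ is
holomorphic in a fixed neighbourhood of $a'u+\ii\R^d$. By the division principle and
periodicity, the bound~\eqref{unif} holds on $a'u+\ii\R^d$ without the factor
$\Delta$. Fourier inversion gives
\begin{equation}\label{unifdecay}
|G_{f,g}(Nv)|\leq C''e^{6\alpha\varrho}\,e^{-a'N|v|}\,\|f\|_\infty\|g\|_\infty,
\qquad N\geq0,
\end{equation}
where $C''$ does not depend on $\varrho$ or $N$.

Fix $M$, let $n\to\infty$, and let $f,g$ be as in Lemma~\ref{lem_bulk}. There are
integers $N_1,N_2$ with $N_1|v|=n+O(1)$ and $N_2|v|=2\sqrt n+O(1)$ such that
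$f'=\tau_{N_1v}f$ is supported in $H$ and $g'=\tau_{N_2v}g$ in $H^c$. Then
$\mu(f;g)=G_{f',g'}((N_1-N_2)v)$, and~\eqref{unifdecay} applies with
$\varrho=4Mn$. By Lemma~\ref{lem_bulk},
\[
\limsup_{n\to\infty}\frac1n\log\cI(n,Mn)\leq-\min(a'-24\alpha M,\;c_3M).
\]
The left-hand side does not depend on $\alpha$, so we may let $\alpha\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $t\in2\K$, $t\neq0$. Choose $a$ and $b$ with $|t|<b<2a$ and $at/|t|\in\K$. For
rational $u$ close to $t/|t|$, the rate $a$ is admissible, by
Lemma~\ref{lem_boot}. Since $\alpha_0(a,b)$ does not depend on $u$, we can also
arrange that $|t^\perp|<\alpha_0$. Then $t$ lies in the set $Z$ of
Lemma~\ref{lem_renewal}. These sets $Z$ are convex neighbourhoods of the origin, as
is $\K$. So the continuations agree with each other, and with the original series,
on their overlaps. They define a meromorphic function on $2\K+\ii\R^d$.

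Locally, each polar set is a union of irreducible components of $\{\Delta=0\}$.
Hence $V$ is a closed analytic hypersurface. It is invariant under
$2\pi\ii\Z^d$. Suppose that it has no point above some $t\in\partial\K$. By
compactness it has no point above a small ball $B$ around $t$. Moving the contour in
the Fourier inversion formula gives $G_{f,g}(x)=O(e^{-(t',x)})$ for all $t'\in B$ and
all local $f,g$. Thus $B\subset\K$, a contradiction.
\end{proof}

\section{Asymptotics of correlations}\label{sec_asym}
The map $\re:V/2\pi\ii\Z^d\to2\K$ is proper, so its image is a closed subanalytic
set. By Theorem~\ref{thm_main}, $\K$ is a connected component of the complement of
this image. Therefore $\partial\K$ is subanalytic, and it has a locally finite
stratification by analytic manifolds~\cite{BM}. This proves the first assertion of
Theorem~\ref{thm_gen}.

Write $z=(z_1,\mathbf z)$ and $\mathbf z=\mathbf t+\ii\mathbf p$. After permuting
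and reflecting coordinates, $\K$ is given near a point of $\mathcal U$ by
$\{t_1<h(\mathbf t)\}$, where $h$ is analytic and $h''$ is negative definite. Above
this neighbourhood the function
\[
F(z)=\re z_1-h(\re\mathbf z)
\]
is nonnegative on $V$, and its zeros on $V$ are the points above $\partial\K$.

If a complex submanifold of $V$ passes through such a zero, then $dF$ vanishes on its
tangent space. This space is complex, so all its vectors $w$ satisfy
$w_1=(\nabla h,\mathbf w)$. In particular, if $V$ is smooth at that point, it is
locally a graph $z_1=\omega(\mathbf z)$, and at that point
\begin{equation}\label{grad}
\nabla\omega(\mathbf z)=\nabla h(\mathbf t).
\end{equation}
We call the point \emph{nondegenerate} if $V$ is smooth there and the Hessian of
$\mathbf p\mapsto\re\omega(\mathbf t+\ii\mathbf p)$ is positive definite. In that
case the local minimum
\[
F_{\min}(\mathbf t')=\min_{\mathbf p'}\re\omega(\mathbf t'+\ii\mathbf p')-h(\mathbf t')
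\]
and the point where it is attained are analytic in $\mathbf t'$ near $\mathbf t$. We
call $t\in\mathcal U$ \emph{good} if every point of $V$ above $t$ is nondegenerate
and has $F_{\min}\equiv0$.

\begin{lem}\label{lem_good}
The good points form an open subset of $\mathcal U$ of full measure.
\end{lem}

\begin{proof}
The first step is an argument of Harvey and Wells~\cite{HW}. The set $V$ is the
union of its smooth part and of countably many complex manifolds of dimension at
most $d-2$. Let $V'$ be one of these manifolds or the smooth part, and let $e$ be
its complex dimension. Let $\mathcal Q\geq0$ be the real Hessian of $F|_{V'}$ at a
zero of $F$. For a tangent vector $w\neq0$ we have $\mathbf w\neq0$, and so
\[
\mathcal Q(w)+\mathcal Q(\ii w)=-h''(\mathbf w,\overline{\mathbf w})>0 .
\]
The kernel of $\mathcal Q$ thus contains no complex line, and $\mathcal Q$ has rank
at least $e$. Zeros of $F|_{V'}$ are critical points. Locally they therefore lie in
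a real manifold $\mathcal M$ of dimension $e$, defined by the vanishing of $e$ first
derivatives of $F|_{V'}$.

If $e\leq d-2$, the projection of $\mathcal M$ to the variable $\mathbf t$ is a null
set. Let $e=d-1$, and consider a zero of $F$ at which the Hessian in $\mathbf p$ has
a null vector $\mathbf q$. The full Hessian is nonnegative, so $(0,\mathbf q)$ lies
in its kernel and is tangent to $\mathcal M$. The point is then critical for the
projection $\mathcal M\to\R^{d-1}$. By Sard's theorem, for almost every $t$ all points
above $t$ are nondegenerate.

For such $t$ these points are isolated in their fibre, hence finite in number modulo
$2\pi\ii\Z^d$. By compactness, the points above a nearby $t'\in\partial\K$ are among
the corresponding local minimizers. Each of the finitely many analytic functions
$F_{\min}$ vanishes either identically or on a null set. Both claims follow.
\end{proof}

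\begin{proof}[Proof of Theorem~\ref{thm_gen}]
Let $t$ be good. For $n_x$ near the normal at $t$, let $t_x\in\partial\K$ be the
point with normal $n_x$. It depends analytically on $n_x$. We have
$\xi(x)=(t_x,x)$, $x_1\asymp|x|$ and $\nabla h(\mathbf t_x)=-\mathbf x/x_1$. Let
$z^j=t_x+\ii p_j(n_x)$ be the points of $V$ above $t_x$, and let $\omega_j$ be the
corresponding graphs. Let $\kappa+1$ be the largest order of a pole of some
$\G_{f,g}$ along one of these graphs. It is finite by~\eqref{OZeq}.

Write $G_{f,g}(x)$ as the Fourier integral of $\G_{f,g}(z)e^{-(z,x)}$ over the torus
$\re z=t_x-\epsilon e_1$. For fixed $\mathbf p$, move the $z_1$ contour to
$\re z_1=(t_x)_1+\epsilon$. To do so uniformly, use a finite smooth partition of
unity in $\mathbf p$, locally constant near each $\mathbf p_j$, with a suitable small
$\epsilon$ on each piece. This is possible, for $\mathcal N$ small, because $V$ is
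closed and meets each $z_1$-line in a discrete set. The only poles crossed are
$z_1=\omega_j(\mathbf z)$, for $\mathbf p$ near $\mathbf p_j$. Up to an error
$O(e^{-\xi(x)-c|x|})$, we obtain
\[
G_{f,g}(x)=\sum_j\sum_{k=0}^{\kappa}x_1^k\int\chi_j(\mathbf p)\,
c^{f,g}_{j,k}(\mathbf z)\,e^{-x_1\omega_j(\mathbf z)-(\mathbf z,\mathbf x)}\,d\mathbf p,
\qquad\mathbf z=\mathbf t_x+\ii\mathbf p .
\]
Here $\chi_j$ is a cutoff equal to $1$ near $\mathbf p_j$. The function
$c^{f,g}_{j,k}$ is holomorphic, being a constant multiple of the Laurent coefficient
of $(z_1-\omega_j)^{-k-1}$ in $\G_{f,g}$.

By~\eqref{grad} the phase is stationary at $\mathbf p=\mathbf p_j(n_x)$, and its real
part has a nondegenerate minimum there. The stationary phase formula for complex
phases \cite[Theorem~7.7.5]{Ho} gives~\eqref{OZgen}. The amplitude $\Psi_j^{f,g}$ is
$c^{f,g}_{j,\kappa}(\mathbf t_x+\ii\mathbf p_j)$ times a nonvanishing analytic factor
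which does not depend on $f,g$.

Differentiating~\eqref{grad} along $\mathbf t\mapsto\mathbf t+\ii\mathbf p_j$ gives
$\omega_j''\cdot(1+\ii\,d\mathbf p_j)=h''$. The complexification of this map is
therefore locally biholomorphic, and a nonzero holomorphic function cannot vanish
identically along it. Since some $c^{f,g}_{j,\kappa}$ is not identically zero, neither
is $\Psi_j^{f,g}$.
\end{proof}

We record three by-products of this proof.
\begin{enumerate}
\item The error in~\eqref{OZgen} is uniform over $f,g$ bounded by $1$ and supported
in a given ball. This follows from~\eqref{OZeq} and the division principle.
\item For $y\in\Z^d$ we have $\Psi_j^{f,\tau_yg}=e^{-(z^j,y)}\Psi_j^{f,g}$. These
characters are distinct. So, in a given direction, the nonzero bilinear forms
$(f,g)\mapsto\Psi_j^{f,g}$ are linearly independent.
\item Each of these forms has finite rank. Indeed, the leading Laurent coefficient
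at $z^j$ can be computed on a complex line transversal to $V$ on which
$\Delta\not\equiv0$. By~\eqref{OZeq} it depends on $f$ only through a jet of $\W_L^f$,
whose order is determined by $\Delta$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm_fluid}]
Being unique, $\mu$ is invariant under all Euclidean motions. Let $t\in\K$. By the
Banach--Steinhaus theorem, $e^{(t,x)}G_{f,g}(x)$ is bounded uniformly in $x\in\Z^d$ and
in $f,g$ bounded by $1$ and supported in a given ball. Applying this to $\tau_yg$,
$y\in[0,1)^d$, shows that it is bounded on $\R^d$. Thus $\K$ is the interior of the set
of $t$ for which all these functions are bounded on $\R^d$. It is rotation invariant,
hence a ball.

Let $f=\exp(-\sum_yU(y))$, where the sum runs over the particles. This is a local
function. The Gibbs property gives $\rho_1=\mathsf z\mu(f)$ and
$\rho_2(0,x)=\mathsf z^2e^{-U(x)}\mu(f\,\tau_xf)$. Up to an entire function, the
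transform of $\rho_2-\rho_1^2$ is therefore
\[
\mathsf z^2\int_{[0,1)^d}e^{(z,y)}\,\G_{f,\tau_yf}(z)\,dy .
\]
It is meromorphic for $|\re z|<2m$, because $\Delta\,\G_{f,\tau_yf}$ is holomorphic and
locally bounded uniformly in $y$.

Now let $m<\infty$, so that $\mathcal U=\partial\K$. Choose $v\in\Z^d$ whose direction
$e=v/|v|$ lies in a set $\mathcal N$ of Theorem~\ref{thm_gen}, and such that some form
$\Psi_j(e)$ is nonzero. Collecting equal phases in~\eqref{OZgen} gives
\begin{equation}\label{ray}
(N|v|)^{\frac{d-1}2-\kappa}\,e^{mN|v|}\,G_{f,g}(Nv)
=\sum_\vartheta\vartheta^N\,b_\vartheta(f,g)+O(1/N).
\end{equation}
Here $\vartheta$ runs over finitely many distinct numbers of modulus one. By (2) and
(3), the forms $b_\vartheta$ have finite rank and are not all zero.

Each $b_\vartheta$ is recovered from the left-hand side of~\eqref{ray} as a Ces\`aro
limit. Hence $b_\vartheta(\tau_xf,\tau_xg)=b_\vartheta(f,g)$ for $x\in\R^d$, the map
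$s\mapsto b_\vartheta(f,\tau_{se}g)$ is measurable, and
$b_\vartheta(f,\tau_vg)=\vartheta e^{-m|v|}b_\vartheta(f,g)$. It follows that
$e^{ms}\tau_{se}$ acts on the finite dimensional quotient of the local functions by
$\{g:b_\vartheta(\cdot,g)=0\}$. This one-parameter group is measurable, hence
continuous. It equals the scalar $\vartheta$ at $s=|v|$, so it is bounded, and hence
diagonalizable with imaginary exponents. Therefore
\[
e^{ms}\,b_\vartheta(f,\tau_{se}g)=\sum_qe^{\ii qs}\,b_{\vartheta,q}(f,g),
\]
a finite sum over real $q$ with $e^{\ii q|v|}=\vartheta$. Apply~\eqref{ray} to
$\tau_{se}g$ with $0\leq s<|v|$. This proves~\eqref{OZfluid} on the ray $\R_+e$.
Rotating $f$ and $g$ gives all other directions. In both steps the error is uniform,
by~(1).
\end{proof}

\section{Ferromagnets}\label{sec_ferro}
For a ferromagnet, every $\gamma_\Lambda$ preserves increasing functions and satisfies
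the FKG inequality. We combine this with Lemma~\ref{lem_split} in a Perron--Frobenius
argument.

An \emph{increment} of $F$ is the change in $F$ when one spin is raised. Write
$F'\preceq F$ if $F-F'$ is increasing. For complex $F'$, write $|F'|\preceq F$ if
$\re(e^{\ii\theta}F')\preceq F$ for all $\theta$. This means that the increments of
$F$ dominate those of $F'$ in modulus.

We need infinite sums of local functions. Let $\mathcal F$ be the space of functions
$F$, modulo constants, of the configurations on $\partial H$ with finitely many spins
different from $o$, such that each $\nabla_kF$ extends continuously to
$S^{\partial H}$ and $\delta_k(F)=O(e^{\alpha|k|})$. The truncations $O_{\Lambda^c}F$ to
finite sets $\Lambda$ are local, and they are increasing if $F$ is. As
$\Lambda\uparrow\partial H$, each $\nabla_kO_{\Lambda^c}F$ converges uniformly to
$\nabla_kF$ and stays bounded by $\delta_k(F)$. By Lemmas~\ref{lem_cov}
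and~\ref{lem_second} and dominated convergence, $\mu(F;g)$ and $TF\in\mathcal F$ are
defined as limits. The FKG inequality and the monotonicity of $T$ persist.

\begin{lem}\label{lem_pos}
\textup{(a)} $\K$ is bounded.
\textup{(b)} If $g$ is local, increasing and not constant, then $\mu(\sigma_i;g)>0$ for
all $i$.
\textup{(c)} If $F\in\mathcal F$ is increasing and not constant, then all increments
of $TF$ are strictly positive. The same holds for $\gamma_Hf$ if $f$ is local,
increasing, not constant and supported in $H$.
\end{lem}

\begin{proof}
Let $J_{k-k'}>0$. Raising $\sigma_{k'}$ from $s$ to $s'$ increases the conditional
probability of each event $\{\sigma_k\geq s_0\}$, $s_0>\min S$, by at least a constant
$c>0$. So, for increasing $F$, the corresponding increment of $\gamma_{\{k\}}F$ is at
least
\[
c\,\bigl(F|_{\sigma_k=\max S}-F|_{\sigma_k=\min S}\bigr),
\]
where $\sigma_{k'}$ may be given either of the values $s,s'$. Thus strict dependence on
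a spin can be moved along a path by single-site kernels.

Start from $\sigma_x$ and follow a shortest path to $0$. We obtain
$\tilde F\succeq c'^{\,|x|_1}\sigma_0$ with
$\mu(\tilde F;\sigma_0)=\mu(\sigma_x;\sigma_0)$. By FKG this covariance is at least
$e^{-C|x|}$, which gives~(a).

For (b), move the dependence of $g$ to the site $i$. We obtain an increasing
$\tilde g$ which depends on $\sigma_i$, with $\mu(\sigma_i;\tilde g)=\mu(\sigma_i;g)$. By
FKG this is at least the mean of the conditional covariance given all other spins,
which is positive.

For (c), let $i\in\partial H$. Since $H$ is connected, we can move the dependence of
$\tau_{-v}F$ (or of $f$) inside $H$ to a site coupled to $i$, and then to $i$. We obtain
an increasing $\tilde F$ with $TF=\gamma_H\tilde F$. For any fixed spins outside $H$,
each increment of $\tilde F$ at $i$ is a continuous, nonnegative and nonzero function of
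the spins in $H$. By monotonicity, the increment of $\gamma_H\tilde F$ is at least its
average under a measure of full support.
\end{proof}

Fix $t\in\partial\K$. Choose $u$, $Z\ni t$ and $v$ as in the proof of
Theorem~\ref{thm_main}, with $\pi$ the identity. Then $e^{-(t,v)}>\|R\|$. Since
$t^\perp\in\K$, we have $t-su\in\K$ for small $s>0$.

For complex $\zeta\perp u$ with $|\re\zeta|<\alpha$, define
\[
\Sigma_\zeta f=\sum_{y\in\Gamma}e^{-(\zeta,y)}\tau_yf\in\mathcal F,\qquad f\in\cB,
\]
and give $\cB_\zeta=\Sigma_\zeta\cB$ the quotient norm. The operator $T$ commutes with
$\Sigma_\zeta$. So does the map $F\mapsto\sum_kF_k^\circ$, since $F_k^\circ$ is
determined by $\nabla_kF$. The splitting $T=R+\mathsf J\mathsf A$ therefore descends to
$\cB_\zeta$. There the norm of $R$ is no larger than on $\cB$, and $\mathsf J\mathsf A$
factors through $\mathcal X$. With $\lambda=e^{(z,v)}$ and $\zeta=z^\perp$, the function
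$\Delta(z)$ is the determinant of this finite rank perturbation. By the
Weinstein--Aronszajn formula \cite[IV.6.1]{Ka}, its order of vanishing in $\lambda$ is
the algebraic multiplicity of $1/\lambda$ as an eigenvalue of $T$ on $\cB_\zeta$. Also,
by~\eqref{transfer},
\begin{equation}\label{resolv}
\G^+_{f,g}(z)=\mu\bigl((1-\lambda T)^{-1}\Sigma_\zeta\gamma_Hf\,;\,g\bigr).
\end{equation}

\begin{lem}\label{lem_PF}
Let $\zeta=t^\perp$. The spectral radius of $T$ on $\cB_\zeta$ is $e^{-(t,v)}$. It is an
algebraically simple eigenvalue, with an eigenfunction $F$ whose increments are all
positive. For real $p\perp u$, every eigenfunction in $\cB_{\zeta+\ii p}$ whose
eigenvalue has modulus $e^{-(t,v)}$ is a multiple of $F$.
\end{lem}

\begin{proof}
Let $\mathfrak r$ be the spectral radius, and let
$F_0=\Sigma_\zeta\sum_{i\in\partial_0}\sigma_i$. Every $F'\in\cB_{\zeta+\ii p}$
satisfies $|F'|\preceq CF_0$ for some $C$, and hence $|T^NF'|\preceq CT^NF_0$. By
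Theorem~\ref{thm_main}, $\Delta$ has a zero above $t$. So for some $p$ there is an
eigenvalue of modulus $e^{-(t,v)}$, and $\mathfrak r\geq e^{-(t,v)}>\|R\|$.

Thus $\mathfrak r$ exceeds the essential spectral radius. The increasing functions
form a closed generating cone in the real part of $\cB_\zeta$, and $T$ preserves it.
Under these conditions the Krein--Rutman theorem, in the form of~\cite{Nu}, gives a
nonzero increasing $F$ with $TF=\mathfrak rF$. By Lemma~\ref{lem_pos}(c) its increments
are positive. Modulo $\Gamma$ they are indexed by a compact set, so
$cF_0\preceq F\preceq CF_0$. For $i\in\partial_0$ and small $s>0$, the FKG inequality
gives
\[
0<\mathfrak r^N\mu(F;\sigma_i)\leq C\sum_{j\in\partial_0}\sum_{y\in\Gamma}
e^{(\zeta,y)}G_{\sigma_j,\sigma_i}(Nv+y)\leq C_s\,e^{-N(t-su,v)} .
\]
Hence $\mathfrak r=e^{-(t,v)}$.

Let $TF'=\mathfrak re^{\ii\phi}F'$ with $0\neq F'\in\cB_{\zeta+\ii p}$. By compactness we
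can normalize $F'$ so that $|F'|\preceq F$ and so that some increment of
$F-\re(e^{\ii\phi}F')$ vanishes. This function equals $\mathfrak r^{-1}T(F-\re F')$. By
Lemma~\ref{lem_pos}(c), $\re F'=F$. Together with $|F'|\preceq F$ this forces $F'=F$.
Finally, there is no Jordan block, because $|\mathfrak r^{-N}T^NF'|\preceq CF$ for every
$F'\in\cB_\zeta$, uniformly in $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ferro}]
By Lemma~\ref{lem_PF}, the zeros of $\Delta$ above $t$ are the points $t+\ii q$ with
$e^{\ii(q,x)}=1$ for all $x\in\Gamma'$, and they are simple in $\lambda$. Near $t$ the
zero set is therefore a graph $e^{-(z,v)}=\mathfrak r(z^\perp)$, with $\mathfrak r$
holomorphic. The lemma applies to all nearby points of $\partial\K$ as well, so the real
points of this graph make up $\partial\K$ near $t$. Thus $\partial\K$ is analytic.

We next show that only $q\in2\pi\Z^d$ gives a pole. Put
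\[
\mathcal R_q(f,g)=\lim_{s\downarrow0}s\,\G_{f,g}(t+\ii q-su).
\]
The average $\mathcal R$ of the $\mathcal R_q$, over $q$ modulo $2\pi\Z^d$, is the same
limit at $q=0$ for the sublattice sum $\G'_{f,g}$. By~\eqref{resolv} and
Lemma~\ref{lem_PF} the form $\mathcal R$ has rank one. By Lemma~\ref{lem_pos} it is
strictly positive on pairs of nonconstant increasing functions. It is invariant under
simultaneous translations of $f$ and $g$. Consequently
$\mathcal R(f,\tau_yg)=\chi(y)\mathcal R(f,g)$ for a positive character $\chi$ of $\Z^d$.
On the other hand, $\mathcal R_q$ transforms with the character $e^{-(t+\ii q,y)}$. Hence
$\mathcal R_q=0$ unless $q\in2\pi\Z^d$.

This holds at all real points of the graph near $t$, so the residues for the other $q$
vanish on the whole graph. Therefore $t$ is the only point of $V$ above $t$, modulo
$2\pi\ii\Z^d$. The pole there is simple, and its residue is nonzero for nonconstant
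increasing $f,g$.

It remains to prove that the curvature is positive. Take nonconstant increasing $f$ and
$g$, supported in $H$ and $H^c$ respectively. Cauchy's formula for $\G^+_{f,g}$ gives
\[
\sum_{y\in\Gamma}e^{(\zeta',y)}G_{f,g}(Nv+y)=(c(\zeta')+o(1))\,\mathfrak r(\zeta')^N
\]
uniformly for $\zeta'$ near $\zeta$, with $c$ continuous and $c(\zeta)>0$. Suppose that
$s\mapsto\log\mathfrak r(\zeta+sw)$ has zero second derivative at $s=0$, for some real
$w\perp u$, $w\neq0$. If this function is affine, then $\partial\K$ contains a segment.
Being closed and everywhere analytic, $\partial\K$ then contains a line, contrary to
Lemma~\ref{lem_pos}(a). Otherwise its Taylor series is $a_0+a_1s+a_ks^k+\cdots$, with
$k\geq3$ and $a_k\neq0$. Let $Y_N$ have law proportional to
$e^{(\zeta,y)}G_{f,g}(Nv+y)\geq0$. The moment generating functions of
$N^{-1/k}((w,Y_N)-a_1N)$ converge to $\exp(a_ks^k)$. The limit law would have mean and
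variance zero without being a point mass, which is impossible.

So $\mathcal U=\partial\K$. In the notation of Section~\ref{sec_asym}, $\omega$ is the
analytic continuation of $h$, and its Hessian in $\mathbf p$ is $-h''>0$. Every point is
therefore good, with a single phase $p_1=0$ and with $\kappa=0$. The asymptotic formula
follows from the proof of Theorem~\ref{thm_gen} and compactness of the sphere. For
nonconstant increasing $f,g$ the amplitude is nonzero, and it is nonnegative by FKG.
\end{proof}

\section{Particles in lattice Quantum Field Theories}\label{sec_QFT}
A gap in a spectrum does not by itself produce particles, since the spectrum might
begin with a continuum. Isolated mass shells are known at weak coupling
\cite{PL,BF,MZ}, and at small momentum for the Ising model with
$\beta<\beta_{\mathrm c}$~\cite{CIV04}. A recent preprint~\cite{O3} obtains an isolated
mass for the continuum planar $O(3)$ model, using correlation inequalities and a count of
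states below the two-particle threshold. On the lattice, Theorem~\ref{thm_main} gives a
model-independent statement.

Suppose that the interaction is invariant under $x_1\mapsto-x_1$, and that it couples
only equal or adjacent layers $\{x_1=\mathrm{const}\}$. The layers then form a reversible
Markov chain. Let $\mathsf T$ be its transition operator. On the span of the functions
$\mathsf T^Nf$, with $f$ local in the layer $\{x_1=0\}$, put
\[
\langle f,g\rangle_{\mathbf p}=\sum_{\mathbf x\in\Z^{d-1}}e^{\ii(\mathbf p,\mathbf x)}\,
\mu(\bar f;\tau_{(0,\mathbf x)}g).
\]
This is a continuous spectral density, so it is a nonnegative form. On the completion,
$\mathsf T$ induces a self-adjoint contraction $\mathsf T(\mathbf p)$. The operator
$\mathsf T$ on centred functions is the direct integral of the $\mathsf T(\mathbf p)$.

\begin{thm}\label{thm_part}
Assume~\eqref{SM}, and let $m=\sup\{s:se_1\in\K\}$. Then
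$\sup_{\mathbf p}\|\mathsf T(\mathbf p)\|=e^{-m}$. For every $b<2m$, the spectrum of
$\mathsf T(\mathbf p)$ outside $(-e^{-b},e^{-b})$ consists of finitely many eigenvalues,
whose total multiplicity is bounded uniformly in $\mathbf p$. They have the form
$e^{-z_1}$, where $z_1$ solves an analytic equation $\Delta(z_1,\ii\mathbf p)=0$.
\end{thm}

\begin{proof}
For local $f,g$ in the layer,
\[
\langle f,\mathsf T(\mathbf p)^Ng\rangle_{\mathbf p}
=\sum_{\mathbf x}e^{\ii(\mathbf p,\mathbf x)}\,G_{\bar f,g}(N,\mathbf x).
\]
This is $O(e^{-sN})$ for every $s<m$, so $\|\mathsf T(\mathbf p)\|\leq e^{-m}$.
Conversely, suppose that all these norms are at most $e^{-m'}$. The Markov property gives
$G_{f,g}(x)=O(e^{-m'|x_1|})$ for all local $f,g$. Interpolating with the bound
$O(e^{-c_1|x|})$ shows that $m\geq m'$.

The matrix element $\langle f,(1-e^{z_1}\mathsf T(\mathbf p))^{-1}g\rangle_{\mathbf p}$
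differs from $\G_{\bar f,g}(z_1,\ii\mathbf p)$ by a function holomorphic for
$\re z_1>0$. Apply Lemmas~\ref{lem_renewal} and~\ref{lem_boot} with $u=e_1$, and with $b$
slightly increased. We have $\Delta(\cdot,\ii\mathbf p)\not\equiv0$ for every
$\mathbf p$. By Rouch\'e's theorem and compactness, the number of its zeros with
$0\leq\re z_1\leq b$, modulo $2\pi\ii$, is bounded uniformly in $\mathbf p$. By Stone's
formula, the spectral measures outside $(-e^{-b},e^{-b})$ are carried by the
corresponding points $e^{-z_1}$. By~\eqref{OZeq}, the residue at a zero of order $k$ is a
form of rank at most $k\dim\mathcal X$. This bounds the multiplicities.
\end{proof}

In particular, when $m<\infty$, the excitations of lowest energy are one-particle states.

\end{document}
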